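\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathtt F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\sC}{\mathsf C}
\newcommand{\sV}{\mathsf V}
\newcommand{\ep}{\varepsilon}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\Dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Lip}{Lip}

\title[Compressible viscoelastic flows]{Global Existence in Critical Spaces for Compressible Viscoelastic Flows, Uniformly down to Zero Shear Viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

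\begin{abstract}
The Cauchy problem for compressible viscoelastic flows near equilibrium is studied in $\R^N$, $N\ge2$. Global solutions are constructed in critical Besov spaces under a smallness condition that is uniform in the shear viscosity, which is allowed to vanish. The density and the deformation gradient have the same regularity as in the theorem of Hu and Wang, and no spatial weight is imposed. One additional norm of the velocity is used, and the uniform estimate is shown to fail without it. The proof rests on null form estimates in a space that measures the energy flux of shear waves through Lipschitz hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the system of compressible viscoelastic flows with Hookean elasticity in $\R^N$, $N\ge2$:
\begin{equation}\label{sys}
\begin{cases}
\rho_t+\Dv(\rho u)=0,\\
(\rho u)_t+\Dv(\rho u\otimes u)-\mu\Delta u-(\lambda+\mu)\nabla\Dv u+\nabla P(\rho)=\alpha\Dv(\rho\F\F^\top),\\
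\F_t+u\cdot\nabla\F=\nabla u\,\F .
\end{cases}
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the deformation gradient $\F$. We assume that $\alpha>0$, that $P$ is smooth near $1$ with $P'(1)+\alpha>0$, and that
\begin{equation}\label{visc}
\mu\ge0,\qquad\lambda+\mu\ge0,\qquad\nu:=2\mu+\lambda>0 .
\end{equation}
This contains the usual range $\mu>0$, $2\mu+N\lambda>0$, as well as the case $\mu=0$ of zero shear viscosity. The initial data $(\rho_0,u_0,\F_0)$ are close to $(1,0,I)$ and satisfy the compatibility conditions
\begin{equation}\label{comp}
\Dv(\rho_0\F_0^\top)=0,\qquad(\F_0)_{lk}\partial_l(\F_0)_{ij}=(\F_0)_{lj}\partial_l(\F_0)_{ik}.
\end{equation}

Write $B^s=\dot B^s_{2,1}(\R^N)$. Following Danchin's work \cite{D1} on the Navier--Stokes equations, Hu and Wang \cite{HW} and, independently, Qian and Zhang \cite{QZ} proved global existence for $\mu>0$ when $(\rho_0-1,\F_0-I)$ is small in $B^{N/2-1}\cap B^{N/2}$ and $u_0$ is small in $B^{N/2-1}$. The result was extended to $L^p$ based spaces in \cite{PX}, and \eqref{comp} was removed for a closely related system in \cite{PXZ}. All these proofs use the shear viscosity to damp the shear waves, and their smallness thresholds depend on $\mu$. For $\mu=0$, global classical solutions were obtained by Hu and Zhao \cite{HZ2,HZ3}; see also Cui and Hu \cite{CH}. These works use the vector field method, so the data must be small in weighted Sobolev spaces of high order. To our knowledge, no global result at critical regularity has been available for $\mu=0$, or uniformly as $\mu\to0$.

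We prove such a result. The change of variables $(t,x)\mapsto(lt,lx)$ preserves \eqref{sys} and divides the viscosities by $l$. It leaves invariant the quantity
\begin{equation}\label{norm}
\mathcal N(\rho,u,\F)=\frac1\nu\|(\rho-1,u,\F-I)\|_{B^{N/2-1}}+\|(\rho-1,\F-I)\|_{B^{N/2}}+\|u\|_{B^{N/2}_\mu},
\end{equation}
where, with $P_k$ the Littlewood--Paley projection to $k/2\le|\xi|\le2k$,
$$\|u\|_{B^{N/2}_\mu}=\sum_{k\in2^{\mathbb Z}}\frac{k^{N/2}}{1+\mu k}\|P_ku\|_{L^2}.$$
Theorem \ref{mt} states that $\mathcal N$ stays small for all time if it is initially small, \emph{with constants independent of both viscosities}. For fixed $\mu>0$, $\mathcal N$ is equivalent to the norm of \cite{HW}, and we recover that theorem. For $\mu=0$, the only smallness required is in $B^{N/2-1}\cap B^{N/2}$, so the velocity need not be Lipschitz. Proposition \ref{opt} shows that the weight in the last term of \eqref{norm} is optimal at high frequencies.

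For incompressible flows, global existence uniformly in the viscosity was proved in weighted spaces in \cite{K,CLLM}. The work closest to ours is that of Zhang and Zhou \cite{ZZ} on the incompressible inviscid system. They observed that its Lagrangian form has nonlinearities of wave map type, and solved it in the critical Besov space with $U^2$ type spaces (cf.\ \cite{CaH}). We use the same kind of structure for the shear waves.

Compressibility brings a new difficulty. At high frequencies the density neither disperses nor gains regularity. It only relaxes, on the time scale $\nu/\alpha$. It therefore acts on the undamped shear waves as an almost static potential of critical regularity, and we must estimate null forms of two waves in $L^2_xL^1_t$ as well as in $L^2_{t,x}$. For this purpose we measure each angular piece of a wave by its $L^2$ norms on \emph{all} transversal Lipschitz hypersurfaces. Both estimates then follow from a weighted form of Mirsky's theorem on chains and antichains \cite{M}. The angular and modulation decompositions are modelled on the null frame spaces of Tataru \cite{Tat} and Tao \cite{Tao}. Null form estimates go back to \cite{KM}, and Lagrangian coordinates were used for compressible flows in critical spaces in \cite{D2}.

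Section 2 introduces the function spaces. Section 3 gives the Lagrangian formulation and the main results. Section 4 treats two linear problems, and Section 5 contains the nonlinear estimates and the proofs of the main results. The properties of the wave space are proved in the appendix (Section 6).

\section{Basic Properties of the Function Spaces}

Implicit constants depend only on $N,\alpha,P$ unless stated otherwise. The letters $k,k_j,\delta$ denote powers of $2$. We set $\Lambda=\sqrt{-\Delta}$ and $\Box=\partial_t^2-\Delta$. A function \emph{has frequency $k$} if its spatial spectrum lies in $\{|\xi|\approx k\}$. The \emph{modulation} of $(\tau,\xi)$ is $\big||\tau|-|\xi|\big|$. Fix an even $\varphi\in C_0^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and let $S_d=\varphi(D_t/d)$. We abbreviate
$$\|f\|_p=\|f\|_{L^p_tL^2_x},\qquad\|f\|_*=\|f\|_{L^2_xL^\infty_t},$$
and write $L^p$ for $L^p_tL^2_x$ when dealing with functions of $(t,x)$. In proofs the given functions are normalized, and $f\in aV$ means $\|f\|_V\ls a$.

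All our norms are translation invariant. Hence Fourier multipliers with integrable kernel are bounded, and $\Lambda$ acts like the factor $k$ on functions of frequency $k$.

\subsection{Besov spaces}
For a family $V=(V_k)$ of norms put
$$\|f\|_{B^s[V]}=\sum_kk^s\|P_kf\|_{V_k},\qquad B[V]=B^{N/2}[V].$$
For $T>0$ let
$$\|f\|_{D(T)}=\inf_{f=f_1+f_2}\big(\|f_1\|_1+T^{1/2}\|f_2\|_2\big),\qquad\|f\|_{Y(T)}=T^{-1}\|f\|_{D(T)},\qquad E=D(1).$$
If $T\le T'$, then $\|f\|_{D(T)}\le\|f\|_{D(T')}\le(T'/T)^{1/2}\|f\|_{D(T)}$, and so $Y(T)\subset Y(T')$. H\"older's inequality and Taylor's formula on intervals of length $T$ give
\begin{equation}\label{el}
\begin{gathered}
T^{-1/2}\|f\|_2\ls\|f\|_{Y(T)}+\|f\|_\infty,\qquad\|f\|_\infty\le\|f\|_*\ls\|f\|_{Y(T)}+\|f_t\|_{D(T)},\\
\|f_t\|_{D(T)}\ls\|f\|_{Y(T)}+T^2\|f_{tt}\|_{Y(T)}.
\end{gathered}
\end{equation}

Write $ab=a\prec b+a\succeq b$, where $a\prec b=\sum_kP_{\le k/8}a\,P_kb$. We use the following standard facts \cite[Chapter 2]{BCD}. If $s_1,s_2\le N/2$, $s_1+s_2>0$ and $s=s_1+s_2-N/2$, then the product and its two parts map
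\begin{equation}\label{prod}
B^{s_1}[V]\times B^{s_2}[L^\infty]\to B^s[V]\quad(V=L^p,\ D(T)),\qquad B^{s_1}[L^2]\times B^{s_2}[L^2]\to B^s[L^1].
\end{equation}
Composition with a smooth function vanishing at $0$ is Lipschitz near $0$ in $B[L^\infty]$, and in its intersection with $B[L^2]$ or $B^{N/2-1}[L^\infty]$.

\subsection{The wave space}
Let $\ep=2^{-10}$ and $\delta\le\ep$. Choose a maximal $\delta$-separated set of points $e\in\mathbb S^{N-1}$, and a smooth partition of unity $\chi_e$ adapted to the caps of radius $2\delta$ about them. A \emph{cell of scale $\delta$} is a triple $c=(\delta,e,\pm)$, and its \emph{velocity} is $\omega=\pm e$. Let $\mathcal C_\delta$ be the set of these cells, and define
$$\Pi_c=\chi_e\Big(\frac\xi{|\xi|}\Big)\varphi\Big(\frac{\tau\pm|\xi|}{\delta^2|\xi|}\Big),\qquad\Pi^\delta=\sum_{c\in\mathcal C_\delta}\Pi_c$$
as Fourier multipliers. At any fixed frequency the kernel of $\Pi_c$ is bounded in $L^1(\R^{1+N})$. Put
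$$\|u\|_c^2=\sup_{\Lip\psi\le\ep/\delta}\ \int_{\R^N}\big|u\big(\psi(z),z+\psi(z)\omega\big)\big|^2dz .$$
Thus $u$ is integrated over the graphs $t=\psi(z)$ in the moving frame $z=x-t\omega$.

\begin{Definition}
For $u$ of frequency $k$, let
$$\|u\|_X=\|u\|_\infty+\sup_\delta\delta\|\Lambda^{1/2}(1-\Pi^\delta)u\|_2+\sup_\delta\Big(\sum_{c\in\mathcal C_\delta}\|\Pi_cu\|_c^2\Big)^{1/2}.$$
For $f\in L^1_{loc}(\R;L^2)$ of frequency $k$, let $\|f\|_{X'}$ be the supremum of $|\iint f\bar v|$ over all $v$ of frequency $k$, compactly supported in time, with $\|v\|_X\le1$.
\end{Definition}

The next three statements are proved in Section 6.

\begin{Proposition}\label{lin}
The following hold for functions of frequency $k$.
\begin{itemize}
\item[(a)] $\|u\|_X\ls\|u\|_\infty+k^{1/2}\|u\|_2$ and $\|f\|_{D(1/k)}\ls\|f\|_{X'}\le\|f\|_1$. If $u$ has modulation $\le d$, then $\|u\|_X\ls d^{1/2}\|u\|_2$. If $f$ has modulation $\gtrsim k$, then $\|f\|_{X'}\ls k^{-1/2}\|f\|_2$.
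\item[(b)] $\|\Pi^\delta u\|_X\ls\|u\|_X$ and $\|\Box\Pi^\delta u\|_2\ls\delta k^{3/2}\|u\|_X$.
\item[(c)] $\|(ku,u_t)\|_X\ls\|(ku,u_t)(0)\|_{L^2}+\|\Box u\|_{X'}$.
\end{itemize}
\end{Proposition}

\begin{Lemma}\label{mult}
Let $h=\sum a_iv_i$ be a finite sum, where the $v_i$ have frequency $k$ and the $a_i$ have spatial spectrum in $\{|\xi|\ls m\}$, with $0\le m\ll k$. Suppose that $|a_i|\le1$ and that $\|(1-S_d)a_i\|_{L^2_tL^\infty_x}\le d^{-1/2}$ for $d\gg m$. Then $\|h\|_X\ls\sum\|v_i\|_X+m^{1/2}\|h\|_2$, the last term being absent if $m=0$.
\end{Lemma}

Define the null forms and the associated trilinear form by
$$Q_{ij}(u,v)=\partial_iu\,\partial_jv-\partial_ju\,\partial_iv,\quad\Q(u,v)=Q_{ij}(\Lambda^{-1}u,\Lambda^{-1}v),\quad\Omega(f,u,v)=\iint f\,Q_{ij}(u,v).$$
The form $\Omega$ is totally antisymmetric. Whenever three frequencies interact, $m$ denotes the smallest and $M$ the largest. By antisymmetry, one of the two derivatives may be placed on the lowest frequency. Hence, at each time,
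\begin{equation}\label{T0}
\Big|\int fQ_{ij}(u,v)\,dx\Big|\ls mM\,m^{N/2}\|f\|_{L^2}\|u\|_{L^2}\|v\|_{L^2}.
\end{equation}

\begin{Proposition}\label{tri}
If $f,u,v$ have frequencies $k_f,k_u,k_v$, then
\begin{align}
|\Omega(f,u,v)|&\ls M\min(k_u,k_v)^{1/2}m^{N/2}\|f\|_2\|u\|_X\|v\|_X,\label{T1}\\
|\Omega(f,u,v)|&\ls k_uk_v\,m^{N/2-1}\|f\|_*\|u\|_X\|v\|_X,\label{T2}\\
\Big|\iint fuv\Big|+\frac{|\Omega(f,u,v)|}{mM}&\ls m^{(N-1)/2}\|f\|_2\|u\|_*\|v\|_X.\label{T3}
\end{align}
In particular, \eqref{T1} also holds with $\|u\|_*$ in place of $\|u\|_X$.
\end{Proposition}

\subsection{Spaces depending on the shear viscosity}
Let $0\le\mu\le1$, $T_k=\mu+1/k$ and $Y_k=Y(T_k)$. If $\mu=0$, we set $Y(\mu)=\{0\}$ and omit all $D(\mu)$ norms. The almost static functions are measured by
$$\|f\|_Z=\|f\|_*+\|f\|_2+\|f_t\|_{X'}+\|f_t\|_{D(\mu)}.$$
Let $\|f\|_{H_k}=\|f\|_\infty+k^{1/2}\|f\|_2$, and let
$$\Sigma_k=Y_k+Z,\qquad G_k=k^{-1}X'+Y(\mu)+Z,$$
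where $k^{-1}X'$ has the norm $k\|\cdot\|_{X'}$. We have $Y_k=Y(1/k)+Y(\mu)$, $H_k\subset X\cap Y(1/k)$ and $G_k\subset\Sigma_k$. Also $\Sigma_k\subset E$ if $k\ge1$, and $E\subset\Sigma_k=Y(1/k)$ if $k\le1$. Moreover,
\begin{equation}\label{crit}
\|f\|_{Z+H_k}\ls\|f\|_*+\|f\|_2+\|f_t\|_{D(T_k)}\ls\|f\|_Z .
\end{equation}
Indeed, let $S=S_d$, where $d$ is a small fixed multiple of $k$. If $f\in L^\infty$ and $f_t\in D(1/k)$, then by \eqref{el}
\begin{equation}\label{S}
(1-S)f\in H_k,\qquad\partial_tSf\in kH_k .
\end{equation}
Since $\partial_tSf$ has modulation $\approx k$, it belongs to $X'$, and \eqref{crit} follows.

The deformation and the specific volume will be measured by
\begin{align*}
\|u\|_{A_k}&=\|u\|_{X+Z}+\|u_t\|_{D(\mu)}+\frac{\|u_t\|_\infty}{k^2T_k}+\frac{\|\Box u\|_{G_k}}{k^2}+\begin{cases}k^{-1}\|u_t\|_X,&\mu k\le1,\\ \|u\|_{\Sigma_k},&\mu k>1,\end{cases}\\
\|\theta\|_{\Theta_k}&=(1+k^{-1})\|\theta\|_\infty+\|\theta\|_2+\|\theta_t\|_E+\frac{\|\theta_t\|_\infty}{k^2T_k}+\frac{\|\theta_{tt}\|_{Y_k}}{k^2}.
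\end{align*}
For pressure waves of frequency $k<1$ we use the norm
$$\|v\|_{R_k}=k^{-1}\|(v,v_t/k)\|_\infty+\|(v,v_t/k)\|_2+k^{-2}\|v_{tt}\|_E,$$
which controls $\|v\|_{\Theta_k}$ and $k^{-1/2}\|v\|_X$.

\begin{Lemma}\label{theta}
$\Theta_k\subset A_k\cap(Z+H_k)$.
\end{Lemma}
\begin{proof}
If $k\ge1$, then $\theta\in Z+H_k$ by \eqref{el} with $T=1$ and \eqref{crit}. If $k<1$, then $\theta\in H_k$, and $\theta_t\in D(1/k)$ by \eqref{el}. In both cases $\theta_t\in D(T_k)$, and $\theta_t\in kH_k$ when $\mu k\le1$. It remains to consider $g=k^{-2}\Box\theta\in\Sigma_k$. By Proposition \ref{lin}(a), $(1-\Pi^\ep)g\in G_k$. By \eqref{S} and Proposition \ref{lin}(b),
$$|\langle\Pi^\ep g,v\rangle|=k^{-2}|\langle(1-S)\theta,\Box\Pi^\ep v\rangle|\ls k^{-1}\|v\|_X.\qedhere$$
\end{proof}

On $\R^+\times\R^N$ we use the restriction norms, block by block. Those built from the $L^p$ and $D(T)$ norms of $f,f_t,f_{tt}$ can be computed directly on $\R^+$, by reflection. All these spaces are complete; for $X$ and $X'$ this follows from Fatou's lemma and Proposition \ref{lin}(a).

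\section{Reformulation and Main Results}

Take $\nu/\sqrt\alpha$ and $\nu/\alpha$ as units of length and time. This changes $\mathcal N$ by a factor bounded above and below in terms of $\alpha$. In all proofs we may therefore assume that
$$\alpha=\nu=1,\qquad0\le\mu\le1,\qquad\beta:=\lambda+\mu=1-\mu .$$

We look for a flow $\Phi(t,x)=x+y(t,x)$. With $w=\nabla y$ and $J=\det(I+w)=1+\theta$, the Eulerian unknowns are defined by
\begin{equation}\label{euler}
(\rho,u,\F)\circ\Phi=(J^{-1},\,y_t,\,I+w).
\end{equation}
The first and third equations of \eqref{sys} then hold identically. The matrix $\sC=J(I+w)^{-\top}$ has divergence free rows. The momentum equation says that $y_{tt}$ is the divergence of the Cauchy stress multiplied on the right by $\sC$, and $\rho\F\F^\top\sC=I+w$. With $L=\Box-\mu\Delta\partial_t$, it becomes
\begin{equation}\label{lag}
Ly=\sC\nabla\sigma+\Dv\sV,\qquad\sigma=\frac{\beta\theta_t}{1+\theta}+p(\theta),\qquad\theta=\Dv y+q .
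\end{equation}
Here $q$ is the sum of the principal minors of $w$ of order at least two, and
$$\sV=\mu w_t\big((I+w)^{-1}\sC-I\big),\qquad p(\theta)=P(1)-P\big((1+\theta)^{-1}\big).$$
We put $p_1=p'(0)=P'(1)$ and $c_0^2=1+p_1>0$.

Let $f=Ly-\Dv\sV$. The first equation of \eqref{lag} reads $(I+w)^\top f=J\nabla\sigma$. With $\curl_{ij}v=\partial_iv_j-\partial_jv_i$, its curl is
\begin{equation}\label{curl}
L\curl_{ij}y=\sum_lQ_{ij}(y^l,f^l)+Q_{ij}(\theta,\sigma)+\curl_{ij}\Dv\sV .
\end{equation}

\begin{Definition}
$\mathfrak X$ is the space of triples $U=(y,\theta,\sigma)$ on $\R^+\times\R^N$, with $y(t)\in B^{N/2}$, for which the following norm is finite:
\begin{align*}
\|U\|_{\mathfrak X}={}&\|\nabla y\|_{B[A]}+\|\theta\|_{B[\Theta]}+\|\sigma\|_{B[\Sigma\cap E]}\\
&+\sum_{k<1}k^{N/2}\big(k^{-1}\|P_k\curl y\|_{A_k}+\|P_k\Dv y\|_{R_k}\big).
\end{align*}
\end{Definition}

Our main result is the following.

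\begin{Theorem}\label{mt}
Let $N\ge2$, $\alpha>0$ and $P'(1)+\alpha>0$. There are positive constants $\gamma,\Gamma,r_0$, depending only on $N,\alpha,P$, with the following property. Let $\mu,\lambda$ satisfy \eqref{visc}, and let the initial data satisfy \eqref{comp} and
$$\mathcal N_0:=\mathcal N(\rho_0,u_0,\F_0)\le\gamma .$$
\begin{itemize}
\item[(i)] System \eqref{sys} has a global solution with these data such that
$$\rho-1,\ \F-I\in C(\R^+;B^{N/2-1}\cap B^{N/2}),\qquad u\in C(\R^+;B^{N/2-1}\cap B^{N/2}_\mu),$$
$$\sup_{t\ge0}\mathcal N(\rho,u,\F)(t)+\nu^{-1/2}\|\rho-1\|_{L^2(\R^+;B^{N/2})}\le\Gamma\mathcal N_0 .$$
\item[(ii)] In the units above, it is the only solution given by \eqref{euler} and \eqref{lag} with $\|U\|_{\mathfrak X}\le r_0$.
\item[(iii)] If $\mu>0$, then $u\in L^1(\R^+;B^{N/2+1})$ and $\rho-1,\F-I\in L^1(\R^+;B^{N/2+1}+B^{N/2})$, with norms at most $C(\mu,\nu)\mathcal N_0$.
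\end{itemize}
\end{Theorem}

\begin{Proposition}\label{opt}
Let $\alpha=\nu=1$, $\rho_0=1$ and $\F_0=I$. Let $u_0$ be divergence free, with spectrum in $\{k/2\le|\xi|\le2k\}$ for some $k\ge1$. If $\|u_0\|_{B_\mu^{N/2}}$ is small enough, then
$$\sup_{t\ge0}\|\F(t)-I\|_{B^{N/2}}\approx\|u_0\|_{B^{N/2}_\mu}\approx(\mu+k^{-1})^{-1}\|u_0\|_{B^{N/2-1}}.$$
The smallness threshold and the constants are independent of $k$ and $\mu$.
\end{Proposition}

\begin{Remark}
Since $\|u_0\|_{B_\mu^{N/2}}\le\mu^{-1}\|u_0\|_{B^{N/2-1}}$, parts (i) and (iii) contain the main theorem of \cite{HW}. By Proposition \ref{opt}, the constant in the estimate of that theorem is at least $c/\mu$. So the last term of \eqref{norm} is needed for a uniform bound.
\end{Remark}

\begin{Remark}
For $N=3$ and fixed $\nu$, the theorem applies to all compatible data that are small in $H^s$, $s>3/2$, uniformly for $0\le\mu\le\nu$. We claim uniqueness only in the class described in (ii).
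\end{Remark}

\section{Estimates of Two Linear Problems}

Let $0\le b\le1$ and $a\in\{1,c_0^2\}$. Let $K(t,\xi)$ solve $K''+b|\xi|^2K'+a|\xi|^2K=0$ with $K(0)=0$ and $K'(0)=|\xi|^2$. The solution of $v_{tt}-b\Delta v_t-a\Delta v=\Delta g$ is
\begin{equation}\label{duh}
v=K_0v(0)+\Lambda^{-2}Kv_t(0)-\int_0^tK(t-s)g(s)\,ds,\qquad K_0=\Lambda^{-2}K'+bK,
\end{equation}
and $K_0'=-aK$. From the characteristic roots we find, for $|\xi|\approx k$, $t\ge0$, $j=0,1,2$ and some $\kappa>0$,
\begin{equation}\label{ker}
|\partial_t^jK|\ls\begin{cases}k^{j+1}e^{-\kappa bk^2t},&bk\le1,\\ b^{-1}\big(b^{-j}e^{-\kappa t/b}+(bk^2)^je^{-\kappa bk^2t}\big),&bk\ge1.\end{cases}
\end{equation}
We set $K=0$ for $t<0$. In this section all functions have frequency $k$, and
$$[v]=\|v(0)\|_{L^2}+(k^2T_k)^{-1}\|v_t(0)\|_{L^2}.$$

\begin{Proposition}\label{shear}
If $Lu=\Delta g$ on $\R^+$, then $\|u\|_{A_k}\approx[u]+\|g\|_{G_k}$.
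\end{Proposition}

\begin{proof}
Since $\|\mu u_t\|_{Y(\mu)}=\|u_t\|_{D(\mu)}$, the operators $\Box$ and $\Box\pm\mu\Delta\partial_t$ are interchangeable in the definition of $A_k$. This gives the lower bound. For the upper bound, it suffices to estimate the solutions of the homogeneous equation, and one solution on $\R$ for each $g\in G_k$. Homogeneous solutions are continued to $t<0$ by the time reversed equation.

\smallskip
\textbf{First Step: $\mu k\le1$.} Put $d_0=\mu k^2$. For a homogeneous solution, \eqref{ker} gives $\|\Box u\|_1\ls k$ and $\mu^{1/2}\|u_t\|_2\ls1$, so Proposition \ref{lin}(c) applies.

We claim that for $f\in X'+d_0^{1/2}L^2$ the equation $L\phi=f$ has a solution with
\begin{equation}\label{phi}
\|(k\phi,\phi_t)\|_X+d_0^{1/2}\|(k\phi,\phi_t)\|_2\ls1 .
\end{equation}
For $\mu=0$ this is Proposition \ref{lin}(c), so let $\mu>0$. At modulation $d$ the symbol of $L$ has size $\gtrsim(d+d_0)(k+|\tau|)$. If $f\in d_0^{1/2}L^2$, we divide by the symbol and sum Proposition \ref{lin}(a) over dyadic $d\ge d_0$.

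If $f\in X'$, let $\Box v=f$ with zero data, and choose $\delta^2\approx\mu k$. By Proposition \ref{lin}(b),(c), the function $(1-\Pi^\delta)v$ satisfies \eqref{phi}. The error is
$$f-L(1-\Pi^\delta)v=\Box\Pi^\delta v+\mu\Delta(1-\Pi^\delta)v_t\in d_0^{1/2}L^2,$$
and it is removed by the previous case. This proves the claim.

The claim covers $g\in k^{-1}X'+Y(\mu)$, because then $\Delta g\in k(X'+d_0^{1/2}L^2)$. If $g\in Z$, solve $L\phi=g_t$ and put $u=\phi_t-\mu\Delta\phi-g$. Then $u_t=\Delta\phi$ and $Lu=\Delta g$, and \eqref{phi} gives $u\in A_k$.

\smallskip
\textbf{Second Step: $\mu k>1$.} By \eqref{ker}, the homogeneous solutions satisfy
$$u\in Y(\mu)\cap L^\infty,\qquad u_t\in D(\mu)\cap\mu k^2L^\infty .$$
So does $u=-K*g$ when $g\in Y(\mu)$. By \eqref{el} and \eqref{crit}, such a function lies in $Z+H_k$, and hence in $A_k$.

Since $k^{-1}X'\subset Y(\mu)$, only $g\in Z$ remains. Let $\tilde g=(1+\mu\partial_t)^{-1}g$. Then $\tilde g\in Z$, $\|\tilde g_t\|_\infty\ls\mu^{-1}\le\mu k^2$, and $L(-\tilde g)=\Delta g-\tilde g_{tt}$. Finally $\Delta^{-1}\tilde g_{tt}=\mu^{-1}\Delta^{-1}(g_t-\tilde g_t)\in Y(\mu)$, which is the previous case.
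\end{proof}

\begin{Proposition}\label{press}
\textup{(a)} Let $k\ge1$, $L\theta=\Delta(\sigma+g)$ and $\sigma=\beta\theta_t+p_1\theta-n_1-n_2$ on $\R^+$. Then
$$\|\theta\|_{\Theta_k}+\|\sigma\|_{\Sigma_k}\ls[\theta]+\|(g,n_1)\|_{\Sigma_k}+\|n_2\|_E+k^{-2}\|\partial_tn_2\|_{Y_k}.$$
\textup{(b)} Let $k<1$ and $v_{tt}-\Delta v_t-c_0^2\Delta v=\Delta h$ on $\R^+$. Then $\|v\|_{R_k}\ls k^{-1}([v]+\|h\|_E)$.
\end{Proposition}

\begin{proof}
We use \eqref{duh} and \eqref{ker} with $b=1$. In (b), the $L^1_t$, $L^2_t$ and $L^\infty_t$ norms of the bound for $(K,K'/k)$ are $O(1/k)$, $O(1)$ and $O(k)$. Young's inequality gives the estimates for $v$ and $v_t$, and the equation gives the one for $v_{tt}$.

In (a), $\theta_{tt}-\Delta\theta_t-c_0^2\Delta\theta=\Delta h$ with $h=g-n_1-n_2$. The homogeneous solution is estimated directly from \eqref{ker}; note that $k^2T_k\ls k^2$ and $\|\theta_{tt}\|_1\ls\|(\theta,\theta_t)(0)\|_{L^2}\ls k^2T_k[\theta]$.

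After extension to $\R$ we can write $h=h_1+h_2$, with $h_1\in Y_k\subset E$, $h_2\in E$ and $\partial_th_2\in k^2Y_k$. Then $\theta=-K*h$ satisfies $\theta\in L^2\cap L^\infty$ and $\theta_t\in E$. We also have $\theta_{tt}\in k^2Y_k$. For the part coming from $h_1$ this follows from the equation, and the other part is $-K'*\partial_th_2$. Now \eqref{el}, applied to $\theta_t$ with $T=T_k$, gives $\|\theta_t\|_\infty\ls T_k^{-1}+k^2T_k\ls k^2T_k$. Thus $\theta\in\Theta_k$. By Lemma \ref{theta} and Proposition \ref{shear}, $\sigma=\Delta^{-1}L\theta-g\in\Sigma_k$.
\end{proof}

\section{Global Existence}

\subsection{Uniform bilinear estimates}
In this subsection the two factors have frequencies $k_1,k_2$, and the product is projected by $P_0:=P_{k_0}$. Only triples whose two largest members are comparable contribute. Put
$$\Xi=(M/k_0)^{3/2}m^{N/2}.$$
Since $N>3/2$, we have $\sum_{k_0}k_0^{N/2}\Xi\ls(k_1k_2)^{N/2}$. Thus a dyadic bound by $\Xi$ sums to a bilinear estimate in the spaces $B[\,\cdot\,]$.

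\begin{Lemma}\label{H}
The function $h=k_0^{-2}P_0Q_{ij}(u,g)$ satisfies
\begin{align}
\|h\|_{G_{k_0}}&\ls\max(1,k_1/k_2)\,\Xi\,\|u\|_{X+Z}\|g\|_{\Sigma_{k_2}},\label{H1}\\
\|h\|_{G_{k_0}}&\ls\Xi\,\|u\|_{Z+H_{k_1}}\|g\|_{\Sigma_{k_2}}.\label{H2}
\end{align}
If $u\in X$ and $g\in Y(1/k_2)+Z$, then the bound \eqref{H1} holds for $k_0\|h\|_{X'}$.
\end{Lemma}

\begin{proof}
If $g\in Y(\mu)$, then $h\in\Xi\,Y(\mu)$ by \eqref{T0}. Testing against $X$ gives the following bounds when the indicated norms equal $1$.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{llll}
\text{norm of }u&\text{norm of }g&\text{bound for }m^{-N/2}k_0\|h\|_{X'}&\text{by}\\ \hline
\|u\|_\infty&k_2\|g\|_1&(M/k_0)(m/k_2)&\eqref{T0}\\
\|u\|_*&k_2^{1/2}\|g\|_2&(M/k_0)(m/k_2)^{1/2}&\eqref{T3}\\
k_1^{1/2}\|u\|_2&\|g\|_*&(M/k_0)(m/k_1)^{1/2}&\eqref{T3}\\
k_1^{1/2}\|u\|_2&k_2^{1/2}\|g\|_2&(M/k_0)\,m\,(k_1k_2)^{-1/2}&\eqref{T0}\\
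\|u\|_X&k_2^{1/2}\|g\|_2&(M/k_0)(k_1/k_2)^{1/2}&\eqref{T1}\\
\|u\|_X&\|g\|_*&k_1/m&\eqref{T2}
\end{array}$$
The first four entries are at most $M/k_0$. The last two are at most $\max(1,k_1/k_2)M/k_0$.

In the remaining case $u,g\in Z$, we show that $h\in\Xi Z$. Bernstein's inequality bounds $\|h\|_*$, $\|h\|_2$ and $\|h_t\|_{D(\mu)}$ by $k_0^{-2}mM\,m^{N/2}$. Since $u_t,g_t\in L^1+M^{1/2}L^2$, the estimates \eqref{T0} and \eqref{T3} give
$$\|h_t\|_{X'}\ls k_0^{-2}mM\,m^{(N-1)/2}M^{1/2}\le\Xi.\qedhere$$
\end{proof}

\begin{Lemma}\label{module}
We have
\begin{align}
\|P_0\Q(u,g)\|_{G_{k_0}}&\ls(k_0/k_2)^2\,\Xi\,\|u\|_{A_{k_1}}\|g\|_{G_{k_2}},\label{M1}\\
\|P_0(ug)\|_{\Sigma_{k_0}}&\ls(k_0/k_2)\,\Xi\,\|u\|_{A_{k_1}}\|g\|_{\Sigma_{k_2}}.\label{M2}
\end{align}
\end{Lemma}

\begin{proof}
If $k_2\ls k_1$, then \eqref{M1} follows from \eqref{H1}. Let $m=k_1\ll k_2$. The case $g\in Y(\mu)$ is immediate. For the other cases, note that $u_t\in mX+D(1/m)$. By the modulation bound in $X$ and \eqref{el}, this gives $\|(1-S_d)u\|_2\ls d^{-1/2}$ for $d\gg m$.

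For $v\in X$ of frequency $k_2$, \eqref{T1} gives $\|\Q(u,v)\|_2\ls m^{(N-1)/2}$. Bernstein's inequality and Lemma \ref{mult} then give $\|\Q(u,v)\|_X\ls m^{N/2}$. By the antisymmetry of $\Omega$,
\begin{equation}\label{Xp}
\|\Q(u,g)\|_{X'}\ls m^{N/2}\|g\|_{X'}.
\end{equation}
This settles $g\in k_2^{-1}X'$.

If $g\in Z$, we claim that $\Q(u,g)\in m^{N/2}Z$. Only the $X'$ norm of its time derivative needs more than Bernstein's inequality. For $\Q(u,g_t)$ we use \eqref{Xp}. For $\Q(u_t,g)$ we use \eqref{T2} if $u_t\in mX$, and \eqref{T0} and \eqref{T3} if $u_t\in D(1/m)$. This proves \eqref{M1}.

The constant in \eqref{M2} equals $(M/k_2)(M/k_0)^{1/2}m^{N/2}$. If $g\in Y_{k_2}$, then the $Y_{k_0}$ norm of $P_0(ug)$ is $\ls\max(1,k_0/k_2)m^{N/2}$, which suffices.

Let $g\in Z$ and $k_2\ls k_1$. For $u\in X$, \eqref{T3} bounds the $Y(1/k_0)$ norm by $(k_0/m)^{1/2}m^{N/2}$. For $u\in Z$, we have $u_t,g_t\in D(T_M)$, so \eqref{crit} bounds the $\Sigma_{k_0}$ norm by $(M/k_0)^{1/2}m^{N/2}$.

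Finally let $g\in Z$ and $k_1\ll k_2$. By \eqref{crit} it suffices to show that $u_tg\in m^{N/2}D(T_{k_2})$. If $\mu k_2>1$, this follows from $u_t\in D(\mu)$. Otherwise $u_t\in mX$, and \eqref{T3} gives $\|u_tg\|_2\ls m^{(N+1)/2}$.
\end{proof}

\begin{Lemma}\label{Q0}
Let $W(u,v)=Q_{ij}(u_t,v_t)-\sum_lQ_{ij}(\partial_lu,\partial_lv)$. Then
$$\|P_0W(u,v)\|_{G_{k_0}}\ls k_0^2k_1k_2\,\Xi\,\|u\|_{A_{k_1}}\|v\|_{A_{k_2}}.$$
\end{Lemma}

\begin{proof}
Assume $k_1\le k_2$, so that $M\approx k_2$ and $m=\min(k_0,k_1)$.

Suppose first that $\mu k_2>1$. Then $v\in\Sigma_{k_2}$, and \eqref{H1} handles the spatial derivatives. By \eqref{T0} and $k_1T_{k_1}\ls\mu k_2$,
$$\|P_0Q_{ij}(u_t,v_t)\|_{Y(\mu)}\ls mM\,m^{N/2}k_1^2T_{k_1}\mu^{-1}\ls mM\,m^{N/2}k_1k_2,$$
which suffices.

Now let $\mu k_2\le1$, and write $\partial=\nabla_{t,x}$. Then $\partial u\in k_1(X+Z)$. Applying \eqref{S} to the $Z$ part of $v$, we write $v=v'+v''$ with $v',\partial v'/k_2\in X$ and $\partial v''\in k_2\Sigma_{k_2}$. The term $W(u,v'')$ is covered by \eqref{H1}. It remains to prove that
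\begin{equation}\label{goal}
\Big|\iint W(u,v')\phi\Big|\ls k_0k_1k_2\,\Xi
\end{equation}
for test functions $\phi\in X$ of frequency $k_0$.

Let $v^\flat=\Pi^\delta v'$ and $\phi^\flat=\Pi^{\delta'}\phi$, where $\delta^2k_2\approx k_1$ and $\delta'^2k_0\approx m$. By Proposition \ref{lin}(b), they obey the same $X$ bounds as $v'$ and $\phi$, and
$$\|\partial(v'-v^\flat)\|_2\ls k_2k_1^{-1/2},\quad\|\phi-\phi^\flat\|_2\ls m^{-1/2},\quad\|\Box v^\flat\|_2\ls k_2k_1^{1/2},\quad\|\Box\phi^\flat\|_2\ls k_0m^{1/2}.$$
By \eqref{T1}, replacing $v'$ by $v^\flat$ in \eqref{goal} costs $Mk_1k_2m^{N/2}$. Replacing then $\phi$ by $\phi^\flat$ costs $M(k_1/m)^{1/2}k_1k_2m^{N/2}$. Both errors are acceptable, because $k_1/m\le M/k_0$. Integration by parts gives
$$2\iint W(u,v^\flat)\phi^\flat=\Omega(\Box\phi^\flat,u,v^\flat)-\Omega(\phi^\flat,u,\Box v^\flat)-\Omega(\phi^\flat,\Box u,v^\flat).$$
By \eqref{T1}, the first two terms are $O(Mk_1k_2m^{N/2})$. In the third, $\Box u\in k_1^2(Y(1/k_1)+Z)$. The last assertion of Lemma \ref{H}, with the two frequencies exchanged, bounds it by $k_0(k_2/k_1)\Xi\,k_1^2$. This proves \eqref{goal}.
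\end{proof}

\begin{Proposition}\label{alg}
On $\R^+$ we have $\|\Q(u,v)\|_{B[A]}\ls\|u\|_{B[A]}\|v\|_{B[A]}$. Every minor of $\nabla y$ is a bounded multilinear function of its rows in $B[A]$.
\end{Proposition}

\begin{proof}
We have $\Box\Q(u,v)=\Q(\Box u,v)+\Q(u,\Box v)+2W(\Lambda^{-1}u,\Lambda^{-1}v)$. So \eqref{M1} and Lemma \ref{Q0} bound $\Delta^{-1}\Box\Q(u,v)$ in $B[G]$. By \eqref{prod}, $\mu\partial_t\Q(u,v)\in B[Y(\mu)]$. For dyadic pieces, \eqref{T0} gives
$$[P_0\Q(u,v)]\ls\frac{mM}{k_1k_2}\Big(\frac M{k_0}\Big)^2m^{N/2}\ls\Xi .$$
Proposition \ref{shear} now gives the first assertion.

Expanded along a row, a minor of order $n\ge2$ is $b\cdot\nabla y^l$. Here $\Dv b=0$, and the nonzero entries of $b$ are, up to sign, minors of order $n-1$. Since $b\cdot\nabla y^l=\sum_{i,j}Q_{ij}(\Delta^{-1}\partial_ib_j,y^l)$, the second assertion follows by induction.
\end{proof}

\subsection{Existence of a Lagrangian solution}

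\begin{Proposition}\label{fix}
There is $r_0>0$, independent of $\mu\in[0,1]$, such that if
$$\eta:=\|\nabla y_0\|_{B^{N/2-1}\cap B^{N/2}}+\|y_1\|_{B^{N/2-1}\cap B^{N/2}_\mu}\ll r_0,\qquad y_0\in B^{N/2},$$
then \eqref{lag} has exactly one solution with $(y,y_t)(0)=(y_0,y_1)$ and $\|U\|_{\mathfrak X}\le r_0$. It satisfies $\|U\|_{\mathfrak X}\ls\eta$.
\end{Proposition}

\begin{proof}
Let $U=(y,\theta,\sigma)\in\mathfrak X$ have small norm $r$, with no relation assumed between its components. Form $w,\sC,\sV,q,f$ from $y$, and put
\begin{gather*}
g=\Delta^{-1}\Dv\big((\sC-I)\nabla\sigma+\Dv\sV\big),\qquad\zeta=\beta\theta_t/(1+\theta),\\
n_1=\big((\sigma-p(\theta))\succeq\theta\big)-p(\theta)+p_1\theta,\qquad n_2=\zeta\prec\theta .
\end{gather*}
Define $\tilde U$ by a linear problem. The function $\tilde y$ has the data $(y_0,y_1)$, $L\curl\tilde y$ equals the right side of \eqref{curl}, and
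\begin{equation}\label{it}
L\Dv\tilde y=\Delta(\tilde\sigma+g),\qquad\tilde\theta=\Dv\tilde y+q,\qquad\tilde\sigma=\beta\tilde\theta_t+p_1\tilde\theta-n_1-n_2 .
\end{equation}
We show that $\|\tilde U\|_{\mathfrak X}\ls\eta+r^2$.

\smallskip
\textbf{Step 1: Preliminary bounds.} By the definition of $\mathfrak X$, Proposition \ref{alg} and \eqref{prod}, the following hold with norm $O(r)$:
$$w,\ \theta,\ \sC-I\in B[A]\cap B^{N/2-1}[L^\infty],\qquad w\in B^{(N-1)/2}[X+Z],\qquad\Lambda^{-1}f\in B[G\cap E].$$
For the last bound at $k<1$, we use $kG_k\subset D(1/k)\subset E$ for $\curl y$, and the norm $R_k$ for $\Dv y$. With norm $O(r^2)$ we have
$$\sV\in B[Y(\mu)]\cap B^{N/2-1}[Y(\mu)],\qquad q\in B[A]\cap B^{N/2-1}[L^\infty\cap L^2].$$

Only the $L^2$ bound on $q$ needs proof. Write $w=w'+w''$ with
$$w'\in B^{N/2-1}[X]\cap B[X],\qquad w''\in B[L^2]\cap B^{N/2-1}[L^\infty].$$
Here $w''$ collects the $Z$ parts and the low frequencies of the gradient part of $y$. A minor of order two has the form $\Q(\Lambda y^a,\Lambda y^b)$. Its terms containing $w''$ are estimated by \eqref{prod}. The others are estimated by $\|P_0\Q(u,v)\|_2\ls m^{(N-1)/2}\|u\|_X\|v\|_X$, which follows from \eqref{T1}. Higher minors are sums of minors of order two multiplied by polynomials in $w$, so \eqref{prod} applies to them.

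For $k<1$ we have $\|P_kq_{tt}\|_E\le k^{-1}\|P_kq_{tt}\|_{Y(1/k)}\ls k\|P_kq\|_{A_k\cap L^2}$. Using \eqref{el} with $T=1$, we deduce that
\begin{equation}\label{qlow}
\sum_{k<1}k^{N/2}\big(k^{-1}\|P_k(q,q_t)\|_E+\|P_kq\|_{\Theta_k}\big)\ls r^2 .
\end{equation}

\smallskip
\textbf{Step 2: Estimate of $\curl\tilde y$.} Let $h$ be the right side of \eqref{curl}. Apply \eqref{M1} to $Q_{ij}(y^l,f^l)=\Q(\Lambda y^l,\Lambda f^l)$, and apply \eqref{H2} and Lemma \ref{theta} to $Q_{ij}(\theta,\sigma)$. This gives $\|\Delta^{-1}h\|_{B[G]}\ls r^2$.

We need the same bound in $B^{N/2-1}[G]$. It holds for the term with $\sV$, and for the curl of any element of $B^{N/2-1}[L^1]$. By \eqref{prod}, this covers $Q_{ij}(\theta,\sigma)=\curl_{ij}(\theta\nabla\sigma)$. It also covers $\sum_lQ_{ij}(y^l,f^l)=-\curl_{ij}(w^\top f)$ for the part of $f$ in $B^{N/2-1}[L^1]$. For the part of $f$ in $B^{N/2-1}[L^2]$, \eqref{T1} gives
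\begin{align*}
k_0^{N/2-2}\|P_0Q_{ij}(P_{k_1}y,P_{k_2}f)\|_{X'}&\ls k_0^{N/2-2}\frac M{k_1}\min(k_0,k_1)^{1/2}m^{N/2}\|P_{k_1}w\|_{X+Z}\|P_{k_2}f\|_2\\
&\ls\Big(\frac{k_0}M\Big)^{1/2}k_1^{(N-1)/2}\|P_{k_1}w\|_{X+Z}\;k_2^{N/2-1}\|P_{k_2}f\|_2,
\end{align*}
which is summable. Proposition \ref{shear} now bounds $\curl\tilde y$ in $B[A]\cap B^{N/2-1}[A]$ by $C(\eta+r^2)$.

\smallskip
\textbf{Step 3: High frequencies of $\Dv\tilde y$, $\tilde\theta$ and $\tilde\sigma$.} We apply Proposition \ref{press}(a) to
$$L\tilde\theta=\Delta(\tilde\sigma+g+\Delta^{-1}Lq).$$
The function $p(\theta)-p_1\theta$ is $O(r^2)$ in $B[L^2]$, and its time derivative is $O(r^2)$ in $B[E]$. By \eqref{el} and \eqref{crit}, it is $O(r^2)$ in $B[\Sigma]$. Together with \eqref{M2} and Step 1, this shows that $g$, $\Delta^{-1}Lq$ and $n_1$ are $O(r^2)$ in $B[\Sigma]$. By \eqref{prod}, $\|\zeta\|_{B[E]}\ls r$ and $\|n_2\|_{B[E]}\ls r^2$.

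It remains to estimate $\partial_tn_2$. For $k\gtrsim1$,
$$\|P_{\le k/8}\zeta\,P_k\theta_t\|_{Y_k}\ls rT_k^{-1}\|P_k\theta_t\|_\infty\le rk^2\|P_k\theta\|_{\Theta_k}.$$
The same bound holds for $P_{\le k/8}\zeta_t\,P_k\theta$, provided that $P_{\le k/8}\zeta_t$ is $O(rk^2)$ in the norm $Y_k$ formed with $L^\infty_x$ instead of $L^2_x$. To check this, note that $\zeta_t$ is a sum of two products $ab$:
$$a=\theta_{tt},\quad b=\frac\beta{1+\theta}\in\R+B[L^\infty];\qquad a=\theta_t,\quad b=-\frac\zeta{1+\theta}\in B[E].$$
Let $r_j=j^{N/2}\|P_j\theta\|_{\Theta_j}$ for dyadic $j$. If $j\ls k$, the contribution of $P_ja$ is $\ls j^2T_jT_k^{-1}r_j\ls k^2r_j$. If $j\gg k$, only the part of $b$ of frequency $j$ matters. Bernstein's inequality from $L^1_x$ to $L^\infty_x$ then gives $(k/j)^Nj^2r_j\le k^2r_j$. Summation in $j$ proves the claim.

Thus the frequencies $k\ge1$ of $\tilde\theta$ and $\tilde\sigma$ have norm $O(\eta+r^2)$. By Lemma \ref{theta}, so do those of $\Dv\tilde y=\tilde\theta-q$ in $B[A]$.

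\smallskip
\textbf{Step 4: Low frequencies.} The function $v=\Dv\tilde y$ solves the equation of Proposition \ref{press}(b) with
$$h=g-n_1-n_2+\beta q_t+p_1q .$$
Since $g=\Delta^{-1}\Dv\Dv(\sigma(\sC-I)+\sV)$, \eqref{prod} shows that $g,n_1,n_2$ are $O(r^2)$ in $B^{N/2-1}[E]$. With \eqref{qlow} we obtain $\sum_{k<1}k^{N/2}\|P_kv\|_{R_k}\ls\eta+r^2$. The bounds for the low frequencies of $\tilde\theta$ and $\tilde\sigma$ follow from \eqref{it} and \eqref{qlow}.

\smallskip
\textbf{Step 5: The fixed point.} All the estimates above are multilinear, apart from compositions with smooth functions. They therefore also show that $U\mapsto\tilde U$ has Lipschitz constant $O(r)$ on the ball of radius $r$. For small $r_0$ there is a unique fixed point in the ball of radius $r_0$, and its norm is $O(\eta)$. Every solution of \eqref{lag} in this ball is a fixed point.

Conversely, let $U$ be a fixed point. Then $\theta=J-1$. Subtract the identity $\zeta=\beta\theta_t-\zeta\theta$ from the last equation of \eqref{it}. We find that $a=\sigma-p(\theta)-\zeta$ satisfies $a=-(a\succeq\theta)$. Since $\theta$ is small, $a=0$ by \eqref{prod}.

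Next, $b=f-\sC\nabla\sigma\in B^{N/2-1}[E]$ satisfies $\Dv b=0$ and $\curl(b+w^\top b)=0$. Hence $b=-\mathbb P(w^\top b)$, where $\mathbb P$ is the Leray projector. Since $w$ is small, $b=0$. Thus $U$ solves \eqref{lag}.
\end{proof}

\subsection{Proof of the main results}
The following fact is well known (cf.\ \cite{D2}).

\begin{Lemma}\label{chg}
If $\Phi=\mathrm{id}+y$ and $\|\nabla y\|_{B^{N/2}}$ is small, then composition with $\Phi$ or $\Phi^{-1}$ is uniformly bounded on $B^s$ for $0\le s\le N/2+1$, and on $B_\mu^{N/2}$.
\end{Lemma}
\begin{proof}
The map $\Phi$ is a bi-Lipschitz $C^1$ diffeomorphism, so both compositions are bounded on $\dot H^s$ for $0\le s<1$. Since $J^{\pm1}$ are multipliers of these spaces, duality gives $-1<s<0$. Real interpolation gives $B^s$ for $0\le s<1$. Larger $s$ are reached by induction, using
$$\nabla(h\circ\Phi)=(\nabla h\circ\Phi)\nabla\Phi,\qquad\nabla(h\circ\Phi^{-1})=\big(\nabla h(\nabla\Phi)^{-1}\big)\circ\Phi^{-1}.$$
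Finally, $B_\mu^{N/2}=B^{N/2}+\mu B^{N/2-1}$ with uniformly equivalent norms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt}]
The second condition in \eqref{comp} says that the rows of $\F_0^{-1}$ are curl free. Thus $\F_0^{-1}=\nabla\Psi$ for a unique diffeomorphism $\Psi$ with $\Psi-\mathrm{id}\in B^{N/2}$. Piola's identity gives $\Dv(\F_0^\top/\det\F_0)=0$. The first condition in \eqref{comp} then gives $\nabla(\rho_0\det\F_0)=0$, so $\rho_0\det\F_0=1$.

Put $y_0=\Psi^{-1}-\mathrm{id}$ and $y_1=u_0\circ\Psi^{-1}$. Then \eqref{euler} holds at $t=0$, and $\eta\ls\mathcal N_0$ by Lemma \ref{chg}. Let $U$ be given by Proposition \ref{fix}.

Each block $P_kw$ is $C^1$ in time, and the Littlewood--Paley series converge uniformly in $t$. Hence $w$ and $y_t$ are continuous and $O(\eta)$ in the spaces of the data. Also $\|\theta\|_{B[L^2]}\ls\eta$. Lemma \ref{chg} transfers these bounds to the functions \eqref{euler}. It also transfers continuity in time, by density of smooth functions and interpolation.

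Both $w$ and $y_t$ belong to $L^2_{loc}(\R^+;B^{N/2})$, and $B^{N/2}\subset\dot W^{1,N}\cap L^\infty$. This justifies the chain rule and the change of variables in the weak form of the equations. So $(\rho,u,\F)$ solves \eqref{sys}, which proves (i). Part (ii) is the uniqueness statement of Proposition \ref{fix}.

For (iii) we let the constants depend on $\mu>0$. We have $\|v\|_2\ls(1+k^{-1})\|v\|_{A_k}$. For $\mu k>1$ this follows from $v\in\Sigma_k\cap L^\infty$. For $\mu k\le1$ it follows from $\|v_t\|_2\ls1$ and $\|Sv\|_2\ls1+k^{-1/2}$. Hence $\|w\|_{B[L^2]}+\|w_t\|_{B[E]}\ls\eta$. Now write \eqref{lag} as
$$Ly-\nabla\Dv(\beta y_t+p_1y)=\Dv\mathsf R .$$
Here $\mathsf R$ is a sum of terms $h(w)w$ and $h(w)w_t$, with $h$ smooth and $h(0)=0$. By \eqref{prod}, $\|\mathsf R\|_{B[L^1]}\ls\eta^2$. Applying \eqref{duh} and \eqref{ker} to $\curl y$ and $\Dv y$ gives
$$\sum_kk^{N/2}\big(\min(1,k^2)\|P_kw\|_1+\|P_kw_t\|_1\big)\ls\eta .$$
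Since $\nabla u\circ\Phi=w_t(I+w)^{-1}$ and $J^{-1}-1+\Dv y\in B[L^1]$, Lemma \ref{chg} gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{opt}]
Here $y_0=0$, $y_1=u_0$ and $\eta\approx\|u_0\|_{B_\mu^{N/2}}$. The upper bound is contained in Theorem \ref{mt}. By Step 2 above,
$$\curl y=\Lambda^{-2}K(t)\curl u_0+O(\eta^2)\quad\text{in }B[L^\infty],$$
where $K$ corresponds to $b=\mu$ and $a=1$. Let $t$ be a small fixed multiple of $(k+\mu k^2)^{-1}$. The equation for $K$ gives $|\xi|^{-2}K(t,\xi)\ge t/2$. Hence $\|w(t)\|_{B^{N/2}}\ge c\eta-C\eta^2$, and Lemma \ref{chg} finishes the proof.
\end{proof}

\section{Appendix}

We prove Proposition \ref{lin}, Lemma \ref{mult} and Proposition \ref{tri}.

\subsection{Waves on Lipschitz graphs}
By scaling we take $k=1$ in this subsection. Let $c\in\mathcal C_\delta$ and $c'\in\mathcal C_{\delta'}$ with $\delta'\le\delta$. We say that $c'$ is \emph{near} $c$ if they have the same sign and $|e-e'|\le4\delta$. This holds whenever $\Pi_c\Pi_{c'}\ne0$, and each $c'$ is near $O(1)$ cells of scale $\delta$.

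Let $c'$ be near $c$ and $\Lip\psi\le\ep/\delta$. The change of frame $z\mapsto z+\psi(z)(\omega-\omega')$ differs from the identity by a map with Lipschitz constant at most $4\ep$. So in the frame of $c'$ the graph of $\psi$ has Lipschitz constant at most $2\ep/\delta$, and the two measures on it are comparable. In particular,
\begin{equation}\label{near}
\|u\|_c\ls\|u\|_{c'}\qquad\text{if $c'$ is near $c$ and }\delta'\le\delta/2 .
\end{equation}

\begin{Lemma}\label{trace}
Let $b$ be a smooth bump function adapted to $\{|\xi|\approx1,\ |\xi/|\xi|-e|\le10\delta\}$. For $\Lip\psi\le2\ep/\delta$, the operator
$$\mathcal T_\psi f(z)=\big(e^{-it\Lambda}b(D)f\big)(z+te)\big|_{t=\psi(z)}$$
is uniformly bounded on $L^2(\R^N)$. For two such functions $\psi_1,\psi_2$, so is the operator whose kernel is that of $\mathcal T_{\psi_1}\mathcal T_{\psi_2}^*$ restricted to $\{\psi_1(z_1)>\psi_2(z_2)\}$.
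\end{Lemma}

\begin{proof}
Take $e=e_N$, and put $\xi=(\delta\eta',\eta_N)$, $\bar z=(\delta z',z_N)$ and $s=\delta^2t$. The kernel of $e^{-it\Lambda}b(D)$ at $z+te$ is a constant multiple of
$$\delta^{N-1}\int e^{i(\bar z\cdot\eta-s\phi(\eta))}b\,d\eta,\qquad\phi=\delta^{-2}(|\xi|-\xi_N).$$
As functions of $\eta$, both $b$ and $\phi$ are uniformly smooth, and $|\nabla\phi|\le60$. If $|t|\le2\ep|z|/\delta$, then $|s|\le2\ep|\bar z|$. Integration by parts then bounds the kernel by $C\delta^{N-1}(1+|\bar z|)^{-N-1}$, whose integral in $z$ is $O(1)$. Schur's test now bounds $\mathcal T_\psi\mathcal T_\psi^*$.

Restricting the kernel of $\mathcal T_{\psi_1}\mathcal T_{\psi_2}^*$ to $\{\psi_1(z_1)>\psi_2(z_1)\}$ gives a bounded operator, since this condition involves $z_1$ only. The two restrictions differ only where
$$|\psi_1(z_1)-\psi_2(z_2)|\le|\psi_2(z_1)-\psi_2(z_2)|\le2\ep|z_1-z_2|/\delta,$$
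and there Schur's test applies again.
\end{proof}

Cells with the other sign are treated by time reversal. Let $h$ have spectrum in the sector of Lemma \ref{trace}, with $|\tau\pm|\xi||\le d$ for the sign of $c$. Then $h$ is an integral over $|s|\le d$ of free waves multiplied by $e^{ist}$. The Cauchy--Schwarz inequality gives the first of the estimates
\begin{equation}\label{tr}
\|h\|_c\ls d^{1/2}\|h\|_2,\qquad\sum_{c\in\mathcal C_\delta}\|\Pi_cu\|_c^2\ls\delta^2\|u\|_2^2,
\end{equation}
and the second follows from it.

\begin{Lemma}\label{orth}
Let $c\in\mathcal C_\delta$ and $\delta'\le\delta$. For each $c'\in\mathcal C_{\delta'}$ near $c$, let $v_{c'}$ be a bounded function of frequency $1$ with spectrum in the support of $\Pi_{c'}$. Then $\|\sum v_{c'}\|_c^2\ls\sum\|v_{c'}\|_c^2$.
\end{Lemma}

\begin{proof}
We work in the frame of $c$. Let $\Lip\psi\le\ep/\delta$ and $T=(\delta\delta')^{-1}$. Take a Schwartz function $\chi\ge0$ on $\R^{1+N}$ with small compact spectrum and with $\chi\ge1$ on the unit ball. Put
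$$a(t,z)=\delta'^N\int\chi\Big(\frac{t-\psi(z_1)}T,\ \delta'(z-z_1)\Big)dz_1 .$$
Then $a\ls1$ everywhere, and $a\gtrsim1$ on the graph of $\psi$. Since $a$ is a superposition of translates of the measure on the graph, $\|av\|_2^2\ls T\|v\|_c^2$.

The spectrum of $a$ lies in $\{|\xi|\ll\delta',\ |\tau+\omega\cdot\xi|\le1/T\}$. Hence the functions $av_{c'}$ have boundedly overlapping spectra. These lie in the sector of Lemma \ref{trace} and satisfy $|\tau\pm|\xi||\ls1/T$. By \eqref{tr}, the integral of $|\sum v_{c'}|^2$ over the graph is at most
$$CT^{-1}\Big\|\sum av_{c'}\Big\|_2^2\ls T^{-1}\sum\|av_{c'}\|_2^2\ls\sum\|v_{c'}\|_c^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{mult}]
The bound for $\|h\|_\infty$ is clear. At scales with $\delta^2\ls m$, the other two parts of the norm are $\ls m^{1/2}\|h\|_2$ by \eqref{tr}.

If $\delta^2\gg m$, let $d$ be a small fixed multiple of $\delta^2$. Then
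$$h=\sum_i(S_da_i)\,\Pi^{\delta/2}v_i+h',\qquad\|h'\|_2\ls\delta^{-1}\sum\|v_i\|_X .$$
The term $h'$ is acceptable by \eqref{tr}. The first sum is annihilated by $1-\Pi^\delta$. For $c'\in\mathcal C_{\delta/2}$, the function $\Pi_c((S_da_i)\Pi_{c'}v_i)$ vanishes unless $c'$ is near $c$. In that case its norm $\|\cdot\|_c$ is $\ls\|\Pi_{c'}v_i\|_{c'}$, by \eqref{near} and the boundedness of $S_da_i$.
\end{proof}

Taking $m=0$, we see that indicator functions of time intervals are uniformly bounded multipliers of $X$, and hence of $X'$.

\begin{proof}[Proof of Proposition \ref{lin}]
Part (a) follows from \eqref{tr}, Bernstein's inequality in time, and duality.

For (b), $\Pi^\delta$ is bounded on $L^\infty$ and on $L^2$, since each of its two halves is a convolution in time conjugated by a wave group. Let $c$ have scale $\delta_1$. If $\delta_1\le\delta$, then $\Pi^\delta\Pi_cu$ is the convolution of $\Pi_cu$ with an integrable kernel. If $\delta_1\ge2\delta$, we use Lemma \ref{orth} and \eqref{near}. This proves the first bound. The second follows by summing $\|\Box(\Pi^{\delta'}-\Pi^{\delta'/2})u\|_2\ls\delta'$ over $\delta'\le\delta$.

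For (c), free waves belong to $X$ by Lemma \ref{trace}. By time cutoffs and Fatou's lemma, it suffices to prove that
$$\|\mathcal If\|_X\ls\|f\|_{X'}\quad\text{for }f\in L^1,\qquad\mathcal If=\int_{-\infty}^te^{-i(t-s)\Lambda}f(s)\,ds .$$
The same argument applies to $\mathcal I^*$ and to the other half wave.

Testing $f$ against truncated free waves bounds $\|\mathcal If\|_\infty$. By (a) and duality, the part of $f$ of modulation $\approx d$ has $L^2$ norm $\ls d^{1/2}\|f\|_{X'}$. Dividing by $\tau+|\xi|$ and summing over $d\gtrsim\delta^2$ bounds the second part of the norm.

For the third part, call
$$a=\sum_{c\in\mathcal C_\delta}\Pi_c(f_c\,ds_c),\qquad\sum\|f_c\|_{L^2(ds_c)}^2\le1,$$
an \emph{atom} of scale $\delta$. Here $ds_c$ is the measure $dz$ on a graph admissible for $c$, the $f_c$ are bounded with compact support, and a cutoff to frequency $1$ is understood. The third part of $\|v\|_X$ is the supremum of $|\langle v,a\rangle|$ over all atoms. In particular $\|a\|_{X'}\ls1$.

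Since $\langle\mathcal If,a\rangle=\langle f,\mathcal I^*a\rangle$, we need $\|\mathcal I^*a\|_X\ls1$. The first two parts of this norm have just been bounded. So it remains to show that $|\langle\mathcal Ia',a\rangle|\ls1$ for any two atoms. Exchanging $\mathcal I$ and $\mathcal I^*$ if necessary, we may assume that their scales satisfy $\delta'\le\delta$.

Put $v_{c'}=\mathcal I\Pi_{c'}(f_{c'}ds_{c'})$, and let $c'$ be near $c$. If $c'$ has the sign $+$, then Lemma \ref{trace} at scale $\delta'$ gives $\|v_{c'}\|_c\ls\|f_{c'}\|_{L^2}$. If $c'$ has the sign $-$, the same bound holds. Indeed, $\mathcal I\Pi_{c'}$ is then the Duhamel operator of the other half wave composed with $\frac{\tau-|\xi|}{\tau+|\xi|}\Pi_{c'}$, which has an integrable kernel. By Lemma \ref{orth},
$$|\langle\mathcal Ia',a\rangle|\ls\sum_c\|f_c\|_{L^2}\Big(\sum_{c'\text{ near }c}\|f_{c'}\|_{L^2}^2\Big)^{1/2}\ls1.\qedhere$$
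\end{proof}

\subsection{Products of transversal waves}

\begin{Lemma}\label{chain}
For measurable $U,V\ge0$ on $\R^2$,
$$\iint UV\,da\,db\le\sup_{\Lip g\le1}\int U(a,g(a))\,da\ \cdot\sup_{\Lip g\le1}\int V(g(b),b)\,db .$$
\end{Lemma}

\begin{proof}
Truncation and mollification do not increase the two suprema. We may therefore assume that $U,V$ are continuous and supported in a square. Order the points of $h\mathbb Z^2$ in that square by declaring $x\le x'$ if $x_1'-x_1\ge|x_2'-x_2|$.

Let $H(x)$ be the largest sum of $U$ over a chain ending at $x$. If $x<x'$, then $H(x)\le H(x')-U(x')$. So for each $s$, the points $x$ with $H(x)-U(x)<s\le H(x)$ form an antichain. Summing $V$ over this antichain and integrating over $0<s\le\max H$ gives
$$\sum UV\le\Big(\max_{\text{chains}}\sum U\Big)\Big(\max_{\text{antichains}}\sum V\Big).$$
A chain lies on a graph $b=g(a)$, and an antichain lies on a graph $a=g(b)$, with $\Lip g\le1$. Multiply by $h^2$ and let $h\to0$, using uniform continuity.
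\end{proof}

Let $c,c'$ be cells of scale $\delta$ with velocities $\omega,\omega'$, and suppose that $s:=|\omega\wedge\omega'|\ge2\delta/\ep$. Let $u,v$ have frequencies $k_u\le k_v$ and spectra in the supports of $\Pi_c$ and $\Pi_{c'}$. Let $m=\min(k_f,k_u)$. We claim that
\begin{equation}\label{tv}
\begin{aligned}
\|P_{k_f}(uv)\|_2&\ls s^{-1/2}m^{(N-1)/2}\|u\|_c\|v\|_{c'},\\
\|uv\|_{L^2_xL^1_t}&\ls s^{-1/2}(k_u\delta)^{(N-2)/2}\|u\|_c\|v\|_{c'}.
\end{aligned}
\end{equation}

For the first bound, take the $x_1$ axis along $\omega-\omega'$, and let $s_1=|\omega-\omega'|\ge s$. Let $U,V$ be the integrals of $|u|^2,|v|^2$ in $x_2,\dots,x_N$, regarded as functions of $a=x_1-t\omega_1$ and $b=x_1-t\omega_1'$. In the frame of $c$, the set $b=g(a)$ is the graph $t=(g(z_1)-z_1)/s_1$. Its Lipschitz constant is at most $2/s_1\le\ep/\delta$. The same holds for $a=g(b)$ and $c'$. So Lemma \ref{chain} gives
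$$\iint UV\,dt\,dx_1\le s_1^{-1}\|u\|_c^2\|v\|_{c'}^2 .$$
Bernstein's inequality in the other $N-1$ variables, applied to $u$ or to the product, gives the first bound.

For the second, write $x=a\omega'+b\omega+x''$ with $x''\perp\omega,\omega'$. Let $U,V$ be the integrals of $|u|^2,|v|^2$ in $(t,x'')$. The linear forms $a(\cdot)$ and $b(\cdot)$ have norm $1/s$. In the frame of $c$, the set $b=g(a)$ is the graph $t=g(a(z))-b(z)$. It is again admissible, and on it $dz=s\,da\,dt\,dx''$. Lemma \ref{chain} gives
$$\iint UV\,s\,da\,db\le s^{-1}\|u\|_c^2\|v\|_{c'}^2 .$$
We conclude by the Cauchy--Schwarz inequality in $t$ and Bernstein's inequality in $x''$, since $|\xi''|\ls k_u\delta$ on the spectrum of $u$.

\begin{proof}[Proof of Proposition \ref{tri}]
The hyperplanes $x\cdot e=\mathrm{const}$ are admissible graphs for the cells $(\delta,e,\pm)$. Writing $v=\Pi^\ep v+(1-\Pi^\ep)v$, we therefore get
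$$\|v\|_{L^2(\R\times\mathcal O)}\ls m^{-1/2}\|v\|_X$$
for every cube $\mathcal O$ of side $1/m$. Tile $\R^N$ by such cubes. On each cube, bound the factor of frequency $m$ in $L^\infty_x$ by $m^{N/2}$ times its $L^2_x$ norm with a weight decaying rapidly away from the cube. H\"older's inequality and the Cauchy--Schwarz inequality over the cubes give \eqref{T3} for $\iint fuv$. The bound for $\Omega$ follows as in \eqref{T0}.

For \eqref{T1} and \eqref{T2}, let $k=k_u\le k_v$ and $\|u\|_X=\|v\|_X=1$. It suffices to prove that
\begin{equation}\label{B}
\|P_{k_f}\Q(u,v)\|_2\ls k^{-1/2}m^{N/2},\qquad\|P_{k_f}\Q(u,v)\|_{L^2_xL^1_t}\ls m^{N/2-1}.
\end{equation}
Decompose the symbol of $\Q$ according to the dyadic size $\vartheta$ of $|\xi\wedge\eta|/(|\xi||\eta|)$. Since $\xi\wedge\eta=\xi\wedge(\xi+\eta)$, only $\vartheta\ls m/k$ occurs. For each $\vartheta$, insert the partition $\chi_e(\xi/|\xi|)\chi_{e'}(\eta/|\eta|)$ at the scale $\delta=2^{-7}\ep\vartheta$. Each $e$ is paired with $O(1)$ directions $e'$ and conversely, and $2\delta/\ep\le|e\wedge e'|\approx\vartheta$.

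Each piece of the symbol is $\vartheta$ times a smooth bump adapted to a product of two sectors. Its contribution is therefore an integral of products of translates of $\chi_eu$ and $\chi_{e'}v$, against a measure of mass $O(\vartheta)$. The bounds below are invariant under such translations. Write
$$\chi_eu=\sum_\pm\Pi_{(\delta,e,\pm)}u+u_e',\qquad\sum_e\|u_e'\|_2^2\ls(\vartheta^2k)^{-1},$$
and similarly for $v$.

\smallskip
\textbf{The first bound in \eqref{B}.} By \eqref{tv} and the Cauchy--Schwarz inequality in $e$, the products of two cell pieces contribute $\vartheta^{1/2}m^{(N-1)/2}$. In the other products, place the primed factor in $L^2$ and the other in $L^\infty$, summing in $e$ at each fixed time. The function of frequency $m$, which is a factor or the projected product, has spatial spectrum of measure $\ls m(\vartheta k)^{N-1}$. By Bernstein's inequality these products contribute $(m/k)^{1/2}(\vartheta k)^{(N-1)/2}$. Both contributions sum over $\vartheta\ls m/k$ to $O(k^{-1/2}m^{N/2})$.

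\smallskip
\textbf{The second bound in \eqref{B}.} We show that each $\vartheta$ contributes at most
\begin{equation}\label{last}
Ck^{N/2-1}\vartheta^{(N-1)/2}\log(1/\delta).
\end{equation}
This is enough, since the sum over $\vartheta\ls m/k$ is $O(m^{N/2-1})$. For two cell pieces, \eqref{last} follows from \eqref{tv}.

For $u_e'\,\Pi_{c'}v$, use the $L^2$ bound for $\Pi_{c'}v$ on the hyperplanes $x\cdot e'=\mathrm{const}$. Bernstein's inequality for $u_e'$ in the $N-1$ directions orthogonal to $e'$ then gives
$$\|u_e'\,\Pi_{c'}v\|_{L^2_xL^1_t}\ls(k\vartheta)^{(N-1)/2}\|u_e'\|_2\|\Pi_{c'}v\|_{c'},$$
which yields \eqref{last}.

For $\chi_eu\cdot v_{e'}'$, it suffices to show that
$$\Big(\sum_e\|\chi_eu\|_{L^\infty_xL^2_t}^2\Big)^{1/2}\ls(k\vartheta)^{(N-1)/2}\log(1/\delta).$$
For the cell pieces this again follows from the hyperplane bound and Bernstein's inequality. Split $u_e'$ into pieces of dyadic modulation $d$, with $\delta^2k\ls d\le k$, the last piece containing all larger modulations. For fixed $\tau$, the spectrum of such a piece has measure $\ls d(k\vartheta)^{N-1}$. Their $L^2$ norms, square summed in $e$, are $\ls d^{-1/2}$. Thus each of the $O(\log(1/\delta))$ values of $d$ contributes $O((k\vartheta)^{(N-1)/2})$. This completes the proof.
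\end{proof}

\end{document}
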